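\documentclass[11pt]{amsart}

\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\def\mc{\mathcal}
\def\mb{\mathbb}
\def\ac{{\rm ac}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\allowdisplaybreaks

\title[Balanced metrics and Fujiki's class $\mathcal C$]
{Balanced metrics and Fujiki's class $\mathcal C$:
the Fino--Vezzoni problem for currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
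Using a heat flow inside an Aeppli class and a monotone approximation of the
K\"ahler condition, we prove that a compact balanced manifold is bimeromorphic
to a K\"ahler manifold as soon as it carries a $\partial\bar\partial$-closed
$(1,1)$-current dominating a Hermitian metric. Nothing is assumed about the
singularities of the current. This solves the bimeromorphic form of the
Fino--Vezzoni problem and contains its recent solution for smooth metrics.
Equivalently, a compact complex manifold lies in Fujiki's class $\mathcal C$ if
and only if it has a balanced class whose positive representatives have bounded
mass. We also show that, on a balanced manifold, Lamari's criterion for a class
to contain a K\"ahler current need only be tested on balanced metrics.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a compact complex manifold of dimension $n\geq2$. A Hermitian metric
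$\omega$ on $X$ is \emph{balanced} if $d\omega^{n-1}=0$, and \emph{pluriclosed}
if $\partial\bar\partial\omega=0$. The manifold lies in \emph{Fujiki's class
$\mc C$} if it is bimeromorphic to a compact K\"ahler manifold.
L.~Alessandrini--G.~Bassanelli \cite{AB95} proved that every manifold in this
class is balanced, while I.~Chiose \cite{Ch14} proved that only its K\"ahler
members have pluriclosed metrics. A.~Fino--L.~Vezzoni asked whether the two
kinds of metrics can coexist on any non-K\"ahler manifold.

\begin{quest}[{\cite[Problem 3]{FV15}}]\label{quest-smooth}
If $X$ has a balanced metric and a pluriclosed metric, is $X$ K\"ahler?
\end{quest}

G.~Ren--K.~Tang \cite{RT26} answered this question affirmatively for threefolds.
S.~Chen--F.~Zheng \cite{CZ26a} did so in every dimension by means of the
pluriclosed flow, and D.~Conti--L.~Marigliano \cite{CM26} gave an independent
proof by a constrained variational problem. Chen--Zheng \cite{CZ26b} then showed
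that $X$ is K\"ahler whenever the metrics in the Aeppli class of a pluriclosed
metric have bounded mass, and deduced the Streets--Tian conjecture.

By Chiose's theorem, these results say nothing about the non-K\"ahler members of
class $\mc C$. Call a real $(1,1)$-current \emph{strictly positive} if it
dominates a Hermitian metric. J.-P.~Demailly--M.~P\u aun
\cite[Theorem 3.4]{DP04} characterized class $\mc C$ by the existence of a
\emph{K\"ahler current}, that is, a closed strictly positive current. The
bimeromorphic form of Question~\ref{quest-smooth} is therefore the following; we
have not found it stated in print.

\begin{quest}\label{quest-current}
If $X$ has a balanced metric and a strictly positive pluriclosed current, does
$X$ lie in class $\mc C$?
\end{quest}

For closed currents, one passes to smooth metrics by approximating the local
potentials and resolving the singularities \cite{Dm92,DP04}. A pluriclosed
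current has no scalar potential, so this reduction is not available. Moreover,
the proofs in \cite{CZ26a,CM26} optimize over the smooth positive forms in an
Aeppli class, and in the present setting there may be no such form. We answer
Question~\ref{quest-current} and obtain descriptions of class $\mc C$ that
involve only balanced metrics.

\begin{mthm}\label{main-thm}
For a compact complex manifold $X$ of dimension $n\geq2$, the following
conditions are equivalent.
\begin{enumerate}[(i)]
\item $X$ lies in Fujiki's class $\mc C$.
\item $X$ has a balanced metric and a strictly positive pluriclosed
$(1,1)$-current.
\item There is a balanced metric $\omega$ such that the masses
$\int_X\omega\wedge\gamma^{n-1}$ are bounded as $\gamma$ ranges over the
balanced metrics with $[\gamma^{n-1}]_{\rm BC}=[\omega^{n-1}]_{\rm BC}$.
\item $X$ has a balanced metric, and no nonzero $\partial\bar\partial$-exact
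current is a weak limit of forms $\gamma_j^{n-1}$ with $\gamma_j$ balanced.
\end{enumerate}
\end{mthm}

Together with \cite{Ch14}, the implication (ii)$\Rightarrow$(i) recovers the
answer to Question~\ref{quest-smooth}, which our proof does not assume.
Condition (iii) is the counterpart in bidegree $(n-1,n-1)$ of the criterion of
\cite{CZ26b}. Bounded mass in a pluriclosed class detects K\"ahler manifolds,
and bounded mass in a balanced class detects class $\mc C$.

A.~Lamari \cite[Lemme 3.3]{La99} showed that positivity of a Bott--Chern class
can be tested on Gauduchon metrics. Whether balanced metrics suffice was studied
by J.~Fu--J.~Xiao \cite{FX14} and, for $\partial\bar\partial$-manifolds, by
D.~Popovici \cite{Po15}. Combining Theorem~\ref{main-thm} with the cone duality
of V.~Tosatti \cite{To26}, we show that they suffice for strict positivity.

\begin{cor}\label{cor-lamari}
Let $X$ be a compact balanced manifold.
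\begin{enumerate}[(i)]
\item The Aeppli class of every strictly positive pluriclosed $(1,1)$-current
contains a K\"ahler current.
\item A class $\alpha\in H^{1,1}_{\rm BC}(X,\mb R)$ contains a K\"ahler current
if and only if there is a Hermitian metric $\omega$ such that
$\int_X\alpha\wedge\gamma^{n-1}\geq\int_X\omega\wedge\gamma^{n-1}$ for every
balanced metric $\gamma$.
\end{enumerate}
\end{cor}

Singular pluriclosed currents arise as direct images of smooth forms. This gives
a second application.

\begin{cor}\label{cor-image}
Let $\pi:W\to X$ be a surjective holomorphic map of compact complex manifolds,
and put $r=\dim W-\dim X$. Suppose that $W$ has a Hermitian metric with
$\partial\bar\partial\omega_W^{r+1}=0$. Then $X$ is balanced if and only if it
lies in class $\mc C$.
\end{cor}

The plan of the proof of (ii)$\Rightarrow$(i) is that of Chen--Zheng and
Conti--Marigliano. One looks for a form $T$ in the given Aeppli class such that
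a multiple $mT^{-1}$ of its inverse is a closed $(n-1,n-1)$-form, and proves that
the torsion of $T$ vanishes. Varying the density $m$ bounds the volumes in the
class. Taking $m$ comparable to the trace of $T$ and cutting off gives a closed
current. We also follow \cite{CM26} in absorbing the cut-off at small
determinants into the torsion, and in concluding with the criterion of
S.~Boucksom--V.~Guedj--C.~H.~Lu \cite{BGL25}.

Two further ingredients allow us to treat currents. The first is a heat flow
that smooths a positive pluriclosed current within its Aeppli class. Its loss of
positivity is uniformly bounded and tends to zero in $L^1$, as in Demailly's
regularization of closed currents \cite{Dm92}. The second replaces the
variational problem by a monotone equation in which $T$ may be indefinite. This
equation is chosen so that an integral version of the second-order estimate of
S.-T.~Yau \cite{Ya78} remains valid where $T$ is not positive. Its density may
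depend on the trace of $T$, so no separate fixed-point argument for the density
is needed.

The balanced hypothesis is used throughout. We do not decide whether it can be
omitted when the current is the $(1,1)$-part of a closed current, and
Corollary~\ref{cor-lamari} makes no claim about classes that are only nonnegative
on balanced metrics.

Section~\ref{sec-prelim} contains two integral identities and the
regularization. Section~\ref{sec-approx} constructs the approximate solutions,
and Section~\ref{sec-estimates} estimates their derivatives.
Section~\ref{sec-proof} proves Theorem~\ref{main-thm} and its corollaries. All
manifolds are connected, and $dd^c=\sqrt{-1}\partial\bar\partial$.

\section{Preliminaries: currents, integral identities, and regularization}
\label{sec-prelim}

This section contains the linear part of the argument. After recalling what we
need about currents, we derive two consequences of the equation $dd^cT=0$ and use
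the first of them to construct the heat flow.

\subsection{Pluriclosed currents}

Fix a balanced metric $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ for which
$dV=\omega^n/n!$ has total mass one. Integrals of functions are taken against
$dV$. We write a real $(1,1)$-form as $T=(T_{i\bar j})$ and a real
$(n-1,n-1)$-form as $Y=(Y^{i\bar j})$, where
\[
T\wedge Y=\langle T,Y\rangle\,dV,\qquad
\langle T,Y\rangle=T_{i\bar j}Y^{i\bar j}.
\]
The metric identifies both with Hermitian endomorphisms, and $\tr$, $\det$ and
$|\cdot|$ refer to this identification. If $G$ is a positive definite
$(1,1)$-form, we regard $G^{-1}=(G^{i\bar j})$ as an $(n-1,n-1)$-form. For
$(1,0)$-forms we put
\[
(\alpha,\beta)_G=\re\bigl(G^{i\bar j}\alpha_i\overline{\beta_j}\bigr),\qquad
\alpha\cdot\beta=(\alpha,\beta)_\omega .
\]
The form $Y$ is closed exactly when
$(\dv Y)^i:=(\det g)^{-1}\partial_{\bar j}(Y^{i\bar j}\det g)$ vanishes, where
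$\det g$ is computed in coordinates.

For a $(1,0)$-form $\beta$, set
$\mathsf E\beta=\sqrt{-1}(\partial\bar\beta-\bar\partial\beta)$. Then
\begin{equation}\label{eq-adjoint}
(\mathsf E\beta)_{i\bar j}=\partial_{\bar j}\beta_i+\partial_i\overline{\beta_j},
\qquad
\int\langle\mathsf E\beta,Y\rangle=-2\re\int\beta_i(\dv Y)^i .
\end{equation}
Aeppli and Bott--Chern cohomology are finite-dimensional, dual to each other, and
computed by either forms or currents; see \cite{Sc07}. Hence every real
pluriclosed $(1,1)$-current is $\vartheta+\mathsf E\beta$, where $\vartheta$ is a
smooth pluriclosed form and $\beta$ has distribution coefficients. The class of a
current is continuous under weak limits. Since $\omega$ is balanced, $\int\tr T$
depends only on the Aeppli class of $T$.

If $T$ is positive and pluriclosed, H.~Skoda's monotonicity formula \cite{Sk82}
shows that $r^{2-2n}$ times its Euclidean mass in a coordinate ball of radius $r$
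is nondecreasing in $r$. In particular,
\begin{equation}\label{eq-skoda}
\int_{B(x,r)}T\wedge\omega^{n-1}\leq C_T\,r^{2n-2}
\qquad(x\in X,\ r>0).
\end{equation}
We denote the absolutely continuous part of a positive current $T$ by $T_\ac$.

\begin{thm}[Boucksom--Guedj--Lu]\label{thm-BGL}
Suppose that $\int_X(\omega+dd^c\varphi)^n$ is bounded as $\varphi$ ranges over
the smooth functions with $\omega+dd^c\varphi>0$. If $X$ carries a closed
positive $(1,1)$-current $A$ with $\int\det A_\ac>0$, then $X$ lies in class
$\mc C$.
\end{thm}

This is the criterion of \cite{BGL25}, since the non-pluripolar product of $A$
dominates $A_\ac^n$; compare \cite[Lemma 6.3]{CM26}. Its first hypothesis is not
automatic \cite{XZ26}, and we shall have to prove it.

\begin{lemma}\label{lem-det}
Let $A_j\geq0$ be integrable $(1,1)$-forms converging weakly to a current $A$,
and let $\mu>0$ be a continuous function. If $\det A_j\geq(1-o(1))\mu$ outside
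sets whose volumes tend to zero, then $\det A_\ac\geq\mu$ almost everywhere.
\end{lemma}

\begin{proof}
For every continuous $Z\geq0$, the arithmetic--geometric mean inequality gives
$\int_XA\wedge Z\geq n\int(\mu\det Z)^{1/n}$ in the limit. By differentiation of
measures, at almost every point we have
$\langle A_\ac,Z\rangle\geq n(\mu\det Z)^{1/n}$ for all $Z\geq0$. Take the
infimum over $\det Z=1$.
\end{proof}

\subsection{Two integral identities}

Let $\nabla$ be the Chern connection of $\omega$, with
$\nabla_k\partial_i=\Gamma^p_{ki}\partial_p$ and torsion
$\Theta^p_{ki}=\Gamma^p_{ki}-\Gamma^p_{ik}$. The balanced condition reads
$\Theta^i_{ki}=0$. Thus $(\dv Y)^i=\nabla_{\bar j}Y^{i\bar j}$, and integration by
parts with $\nabla$ produces no extra term.

Define a second complex-linear connection by
$D_k\partial_i=\Gamma^p_{ik}\partial_p$ and $D_{\bar k}\partial_i=0$. It does not
preserve $\omega$. It does preserve $dV$, because $\Theta^i_{ki}=0$. Put
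\[
\delta(T)_i=g^{k\bar l}D_kT_{i\bar l},\qquad
\langle DT,DZ\rangle=\re\bigl(g^{k\bar l}D_kT_{i\bar j}\,D_{\bar l}Z^{i\bar j}\bigr).
\]
The components of $\partial T$ are
\begin{equation}\label{eq-tau}
\tau_{ki\bar j}=\partial_kT_{i\bar j}-\partial_iT_{k\bar j}
=D_kT_{i\bar j}-\nabla_iT_{k\bar j}.
\end{equation}
If $T\in W^{1,2}$ is pluriclosed, then $\int_X\partial T\wedge\bar\partial\Psi=0$
for every $(n-2,n-2)$-form $\Psi\in W^{1,2}$. In tensor notation,
\begin{equation}\label{eq-weak}
\int\tau_{ki\bar j}\,(\det g)^{-1}\partial_{\bar l}
\bigl(W^{k\bar li\bar j}\det g\bigr)=0
\end{equation}
for every tensor $W\in W^{1,2}$ with $W^{k\bar li\bar j}=W^{i\bar jk\bar l}$.

\begin{lemma}\label{lem-weitzenbock}
There is a smooth endomorphism $\mc R$ of the bundle of real $(1,1)$-forms such
that, for every pluriclosed $T\in W^{1,2}$ and every $Z\in W^{1,2}$,
\begin{equation}\label{eq-weitzenbock}
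\int\langle DT,DZ\rangle
=\re\int\bigl(2\delta(T)-\partial\tr T\bigr)_k(\dv Z)^k
+\int\langle\mc RT,Z\rangle .
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $Z$ smooth. Use
$W^{k\bar li\bar j}=g^{k\bar l}Z^{i\bar j}+Z^{k\bar l}g^{i\bar j}$ in
\eqref{eq-weak}. We have $\dv g^{-1}=0$ and
$\partial_{\bar l}g^{i\bar j}=-\overline{\Gamma^j_{lq}}\,g^{i\bar q}$. Moreover,
$\tau$ is skew in $k,i$, and
$g^{i\bar j}\tau_{ki\bar j}=\partial_k\tr T-\delta(T)_k$. Hence
\begin{equation}\label{eq-weitzenbock-half}
\int\tau_{ki\bar j}\,g^{k\bar l}D_{\bar l}Z^{i\bar j}
=\int\bigl(\delta(T)-\partial\tr T\bigr)_k(\dv Z)^k .
\end{equation}
Now insert \eqref{eq-tau}, and put $V^{\bar j}=\nabla_iZ^{i\bar j}$, the
conjugate of $(\dv Z)^j$. We have
$D_{\bar l}Z^{i\bar j}=\nabla_{\bar l}Z^{i\bar j}+\overline{\Theta^j_{ql}}Z^{i\bar q}$,
and the commutator $[\nabla_i,\nabla_{\bar l}]$ has order zero. Modulo integrals
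of terms that are bilinear and of order zero in $T$ and $Z$, two integrations by
parts give
\[
\int g^{k\bar l}\nabla_iT_{k\bar j}\,D_{\bar l}Z^{i\bar j}
\equiv-\int g^{k\bar l}T_{k\bar j}
\bigl(\nabla_{\bar l}V^{\bar j}+\overline{\Theta^j_{ql}}V^{\bar q}\bigr)
=\int\overline{\delta(T)_q}\,V^{\bar q}.
\]
Add this to \eqref{eq-weitzenbock-half} and take real parts.
\end{proof}

The second identity is a localized form of the familiar fact that a pluriclosed
metric which is conformally balanced is K\"ahler. A function on the bundle of
real $(1,1)$-forms is always evaluated at $T(x)$. We write
$|\tau|_T^2=\sum_{k,i,j}|\tau_{ki\bar j}|^2$ in a $T$-unitary frame.

\begin{lemma}\label{lem-torsion}
Let $T,Y\in W^{1,2}$ satisfy $dd^cT=0$ and $dY=0$. Let $m>0$ and $\phi$ be
locally Lipschitz functions on the bundle of positive definite forms, with $\phi$
compactly supported and extended by zero. Suppose that $Y=mT^{-1}$ wherever
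$T\in\operatorname{supp}\phi$, and put $\ell=\log(\det T/m)$ there. Then
\[
|\partial\ell|_T^2\leq\frac{n-1}2\,|\tau|_T^2
\quad\text{a.e.\ on that set},\qquad
\frac12\int m\phi\,|\tau|_T^2=\int m\,(\partial\ell,\partial\phi)_T .
\]
\end{lemma}

\begin{proof}
Expanding $\partial_i(mT^{i\bar j}\det g)=0$ gives
$T^{i\bar j}\tau_{ki\bar j}=\partial_k\ell$. In a $T$-unitary frame this says
$\partial_k\ell=\sum_{i\neq k}\tau_{ki\bar i}$. The inequality follows, since
$|\tau|_T^2\geq2\sum_{i\neq k}|\tau_{ki\bar i}|^2$.

Take $W^{k\bar li\bar j}=m\phi\,T^{k\bar l}T^{i\bar j}$ in \eqref{eq-weak}. As
$\dv Y=0$, we obtain
\[
\int m\,\tau_{ki\bar j}T^{k\bar l}\,\partial_{\bar l}(\phi T^{i\bar j})=0 .
\]
The derivative of $\phi$ contributes $m(\partial\ell,\partial\phi)_T$ to the real
part. Since
$\partial_{\bar l}T^{i\bar j}=-T^{i\bar q}T^{p\bar j}\partial_{\bar l}T_{p\bar q}$
and $\tau$ is skew in $k,i$, the other term is $-\frac12m\phi|\tau|_T^2$.
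\end{proof}

\subsection{Regularization in an Aeppli class}

We now smooth a positive pluriclosed current without changing its class. What
matters later is that the loss of positivity stays bounded.

\begin{prop}\label{prop-regularization}
Let $T$ be a positive current in the Aeppli class of a smooth real pluriclosed
form $\vartheta$. For $0<t\leq1$ there are smooth forms
$T_t=\vartheta+\mathsf E\beta_t$, with $\beta_t$ smooth, and
$U_t\geq U_t^\circ\geq0$ such that
\[
|T_t-U_t|\leq\Lambda,\qquad \int|T_t-U_t|\leq\Lambda t,\qquad
U_t^\circ\to T_\ac\ \text{ in }L^1\text{ as }t\to0,
\]
where $\Lambda$ is independent of $t$. If $T\geq\omega$, then $U_t\geq\omega/2$
for small $t$.
\end{prop}

\begin{proof}
Define the connection Laplacian $\Delta_D$ by
$\int\langle\Delta_DT,Z\rangle=-\int\langle DT,DZ\rangle$, and put
$\square=\Delta_D+\mc R$. By \eqref{eq-adjoint} and \eqref{eq-weitzenbock}, every
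smooth pluriclosed form $S$ satisfies
\begin{equation}\label{eq-box}
\square S=\mathsf E\bigl(\delta(S)-\tfrac12\partial\tr S\bigr).
\end{equation}
Write $T=\vartheta+\mathsf E\beta_0$ and consider the linear equation
\[
\frac{\partial\beta_t}{\partial t}
=\delta(T_t)-\tfrac12\partial\tr T_t
+\sqrt{-1}\,\partial\im\bigl(g^{k\bar l}\partial_{\bar l}(\beta_t)_k\bigr),
\qquad T_t=\vartheta+\mathsf E\beta_t .
\]
By \eqref{eq-adjoint}, the second-order part of its right-hand side is
$g^{k\bar l}\partial_k\partial_{\bar l}\beta_t$. It therefore has a solution with
initial distribution $\beta_0$, smooth for $t>0$. The last term is killed by
$\mathsf E$. Thus \eqref{eq-box} gives $T_t=e^{t\square}T$.

Put $U_t=e^{t\Delta_D}T$ and $U_t^\circ=e^{t\Delta_D}T_\ac$. Parallel transport
for $D$ is complex-linear on the tangent bundle, so it preserves semipositive
forms. By the maximum principle, so does $e^{t\Delta_D}$. This proves
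$U_t\geq U_t^\circ\geq0$ and the last assertion. The convergence of $U_t^\circ$
is the strong continuity of the semigroup on $L^1$.

Both operators have scalar principal symbol, so their heat kernels are bounded by
$Ct^{-n}e^{-d(x,x')^2/Ct}$ for $t\leq1$; see \cite[Chapter 2]{BGV92}. They differ
by a term of order zero. Duhamel's formula therefore gives
\[
|T_t-U_t|(x)\leq Ct\int_X t^{-n}e^{-d(x,x')^2/Ct}\,(T\wedge\omega^{n-1})(x').
\]
The right-hand side has integral $O(t)$, and it is bounded by \eqref{eq-skoda}.
\end{proof}

\begin{cor}\label{cor-pairing}
In this situation, $\int\langle\vartheta,Y\rangle\geq0$ for every closed
semipositive $(n-1,n-1)$-form $Y$ with $L^1$ coefficients.
\end{cor}

\begin{proof}
We have
$\int\langle\vartheta,Y\rangle=\int\langle T_t,Y\rangle\geq-\int|T_t-U_t|\,|Y|$,
and the last integral tends to zero by dominated convergence.
\end{proof}

\section{A monotone approximation of the K\"ahler condition}
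\label{sec-approx}

From now until the end of \S~\ref{subsec-closed}, we assume condition (ii) of
Theorem~\ref{main-thm}. After scaling, there is a pluriclosed current
$T_0\geq\omega$. Let $\vartheta$ be a smooth representative of its Aeppli class,
and let $\mc K$ be the convex set of positive currents in that class. In this
section we construct forms $T$ in the class for which a suitable extension of
$mT^{-1}$ to indefinite forms is closed.

\subsection{The nonlinear relation}

The construction depends on the following data:
\begin{equation}\label{eq-data}
\rho\in C^\infty(X),\ \rho>0,\qquad u_0\geq2,\qquad a\in\{0,\,1-1/u_0\},
\qquad R\geq0,\qquad T'\in\mc K .
\end{equation}
It also depends on three large parameters $N,L,K$, chosen in this order with
$L,K\geq N$. We shall let $N\to\infty$, and all assertions are made for $N$
sufficiently large in terms of the data. \emph{The constants $C$ and $c>0$ depend
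only on $X$, $\omega$, $T_0$ and $\rho$.} In particular, they are independent of
$u_0$ and $R$. Constants written with arguments, such as $C(N)$, may also depend
on the data.

For a real $(1,1)$-form $T$ at a point of $X$, let $\lambda$ be the least
nonnegative number such that
\[
G:=T+\lambda\omega>0,\qquad \tr G^{-1}\leq N .
\]
Thus $\lambda$ is the positive part of a smooth Lipschitz function of $T$, and
$\tr G^{-1}=N$ where $\lambda>0$. Set
\[
s=1+\tr G+\lambda,\qquad u=\log s,\qquad F=\log\det G-N\lambda .
\]
With $u_1=\log(L/\sqrt n)>u_0$, define the following functions of $u$:
\[
v=\min\{\max\{u,u_0\},u_1\},\qquad f=e^{-v-1/v},\qquad
h=e^{2a\min\{u,u_0\}}\,\frac{f(u_0)}{f(u)} .
\]
Finally, put $B(F)=F+(n-1)\min\{F+R,0\}$ and
\begin{equation}\label{eq-relation}
m=\rho\,h\,e^{-B(F)},\qquad Y^+=mG^{-1},\qquad y=\tr Y^+,\qquad
\ell=F-\log m .
\end{equation}
The function $f$ will be a weight in the gradient estimate, and $h$ is chosen so
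that $fh$ is constant wherever $f$ is not. The slope $n$ of $B$ near $-\infty$
will be needed in the torsion estimate.

The definitions give
\begin{equation}\label{eq-elementary}
\begin{gathered}
|T|\leq\sqrt n\,s,\qquad \lambda\leq|T|+1,\qquad
1\leq h\leq\min\{s^2,e^{u_0}s\},\\
m\geq\rho e^{-F},\qquad N\lambda\leq s+m/\rho .
\end{gathered}
\end{equation}
In particular, $f=f(u_1)$ where $|T|\geq L$, and $fs\leq C$ where $|T|\leq3L$.
For $0<\varepsilon<1$ and $N>1/\varepsilon$ we also have
\begin{equation}\label{eq-m-bound}
m\leq\varepsilon y+C_\varepsilon\,h/s,
\end{equation}
where $C_\varepsilon$ depends only on $\varepsilon$, $n$ and $\rho$. Indeed, if
$m>\varepsilon y$, then $\tr G^{-1}<1/\varepsilon$. Hence $\lambda=0$ and
$G>\varepsilon\omega$, which gives $e^{-B(F)}\leq C_\varepsilon/s$.

Let $0\leq\chi\leq1$ be a smooth function of $|T|$, equal to $1$ on $[0,2L]$ and
to $0$ on $[3L,\infty)$. Let $\kappa$ be a smooth nondecreasing function of
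$|T|$, equal to $0$ on $[0,L]$ and to $K$ on $[2L,\infty)$. Define
\[
\Phi(T)=\chi Y^+-\kappa T .
\]
All these quantities are built from smooth functions by finitely many maxima and
minima. The usual chain rule therefore holds almost everywhere along Lipschitz
paths and Sobolev sections.

\begin{lemma}\label{lem-monotone}
If $K$ is large in terms of $N$ and $L$, then $\Phi$ is uniformly Lipschitz on
the fibers, and
\[
-\langle T_1-T_2,\Phi(T_1)-\Phi(T_2)\rangle\geq c(N,L)\,|T_1-T_2|^2 .
\]
\end{lemma}

\begin{proof}
The Lipschitz property is clear. Differentiate along a segment in one fiber, and
put $H=G^{-1/2}\dot GG^{-1/2}$. Almost everywhere, either $\dot\lambda=0$, or
$\tr G^{-1}$ equals $N$ and has derivative zero. Hence
\[
-\langle\dot T,\dot Y^+\rangle
=m\bigl(|H|^2+B'(F)\dot F^2-(\log h)'\,\dot u\,\dot F\bigr),\qquad
N\dot\lambda=\tr H-\dot F .
\]
Here $B'\geq1$, $0\leq(\log h)'\leq2-2/u_0$ and
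$|\dot u|\leq|H|+|\dot\lambda|$. The expression in parentheses is therefore at
least $(1/u_0-C/N)(|H|^2+\dot F^2)$. On $\{|T|\leq2L\}$ this dominates a positive
multiple of $|\dot T|^2$. The term $-\kappa T$ contributes at least
$\kappa|\dot T|^2$. It remains to take $K$ larger than one plus the Lipschitz
constant of $\chi Y^+$.
\end{proof}

\subsection{Existence and regularity}

Monotonicity lets us solve the equation without a positive starting form.

\begin{prop}\label{prop-existence}
There is a form $T\in W^{1,2}$ in the Aeppli class of $\vartheta$ such that
$Y=\Phi(T)$ is closed and
\begin{equation}\label{eq-orthogonal}
\int\langle T-\vartheta-\mathsf E\beta,Y\rangle=0
\qquad\text{for every smooth }\beta .
\end{equation}
\end{prop}

\begin{proof}
Let $E$ be the $L^2$-closure of the smooth forms $\mathsf E\beta$, and let $P$ be
the orthogonal projection onto $E$. By Lemma~\ref{lem-monotone}, the map
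$T\mapsto T+\varepsilon P\Phi(T)$ is a contraction of $\vartheta+E$ for small
$\varepsilon>0$. At its fixed point, $Y$ is orthogonal to $E$. This gives $dY=0$
and \eqref{eq-orthogonal}.

For regularity, work in a chart; in this proof constants may depend on all the
parameters. Let $\xi$ be a unit $(1,0)$-covector. A $(1,1)$-covector killed by
$\xi\wedge\bar\xi$ lies in the ideal generated by $\xi$ and $\bar\xi$. It
therefore pairs to zero with every $(n-1,n-1)$-covector killed by both $\xi$ and
$\bar\xi$. By Plancherel's theorem, compactly supported $L^2$ forms $U,Z$ of
these bidegrees satisfy
\[
\Bigl|\int U\wedge Z\Bigr|\leq
C\bigl(\|U\|_{H^{-1}}+\|dd^cU\|_{H^{-2}}\bigr)\|Z\|_{L^2}
+C\|U\|_{L^2}\|dZ\|_{H^{-1}} .
\]
Let $\varphi$ be a cut-off function and $\Delta_e$ a difference quotient. Take
$U=\Delta_e(\varphi T)$ and $Z=\Delta_e(\varphi Y)$. Since
$dd^c(\varphi T)\in H^{-1}$ and $d(\varphi Y)\in L^2$, the three negative norms
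are bounded independently of the step $e$.

Put $J=\|\varphi\Delta_eT\|_{L^2}$. The Lipschitz constant of $\Phi$ in the base
variable is $O(1+|T|)$. Together with Lemma~\ref{lem-monotone}, this gives
\[
\|U\|_{L^2}+\|Z\|_{L^2}\leq C(1+J),\qquad
-\int U\wedge Z\geq cJ^2-C(1+J).
\]
Hence $J$ is bounded, and $T\in W^{1,2}$. It follows that $Y\in W^{1,2}$ as well.
\end{proof}

\subsection{The mass estimate}

We now fix $L$ by comparison with the regularizations of $T_0$ and $T'$. This is
where the bounded loss in Proposition~\ref{prop-regularization} is used.

\begin{prop}\label{prop-mass}
One can choose $t=t(N)\to0$ and $L=L(N)$ so that, for all sufficiently large $K$,
\begin{equation}\label{eq-mass}
\int\chi\,(y+m+s)+\int\kappa|T|^2\leq C
\end{equation}
and
\begin{equation}\label{eq-comparison}
\int\chi\,\langle U_t,Y^+\rangle\leq n\int\chi m+\frac1N,
\end{equation}
where $U_t$ is associated with $T'$ by Proposition~\ref{prop-regularization}.
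\end{prop}

\begin{proof}
Let $T_t$, $U_t$ and $\Lambda$ be associated with either $T_0$ or $T'$, and
suppose that $L\geq2\sup|T_t|$. Since
$\langle T,Y^+\rangle=nm-\lambda y$, equation \eqref{eq-orthogonal} becomes
\[
\int\chi\bigl(\langle T_t,Y^+\rangle+\lambda y\bigr)
+\int\kappa\,\langle T-T_t,T\rangle=n\int\chi m .
\]
The second integral is at least $\frac12\int\kappa|T|^2$. Where
$\lambda\geq\Lambda$, the term $\lambda y$ dominates
$|\langle T_t-U_t,Y^+\rangle|$. Where $\lambda\leq\Lambda$, the inequalities
$G\geq\omega/N$ and $h\leq e^{u_0}s$ give $y\leq Nm\leq C(N)$, independently of
$L$ and $K$. Therefore
\begin{equation}\label{eq-basic}
\int\chi\,\langle U_t,Y^+\rangle+\frac12\int\kappa|T|^2
\leq n\int\chi m+C(N)\Lambda t .
\end{equation}
Choose $t\leq1/N$ so that the last term is at most $1/N$ for both currents, and
then choose $L$. This proves \eqref{eq-comparison}.

For $T_0$ we have $U_t\geq\omega/2$. Thus \eqref{eq-basic} and
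\eqref{eq-m-bound}, with $\varepsilon=1/(4n)$ and $h\leq s^2$, give
\[
\int\chi(y+m)+\int\kappa|T|^2\leq C+C\int\chi s .
\]
On the other hand, $s=1+\tr T+(n+1)\lambda$ and $\int\tr T=\int\tr\vartheta$.
Moreover, $(1-\chi)|T|\leq\kappa|T|^2/N$. By \eqref{eq-elementary},
\[
\int\chi s\leq C+\frac CN\Bigl(\int\kappa|T|^2+\int\chi(s+m)\Bigr).
\]
For large $N$, these two inequalities imply \eqref{eq-mass}.
\end{proof}

The forms $T$ now constitute a sequence indexed by $N$; the index is suppressed.
By \eqref{eq-elementary} and \eqref{eq-mass}, the forms $\chi G\geq0$ are bounded
in $L^1$, and
\[
T-\chi G=(1-\chi)T-\chi\lambda\omega\longrightarrow0\quad\text{in }L^1 .
\]
In particular, $\vol\{|T|>L\}\to0$. After passing to a subsequence,
\begin{equation}\label{eq-limit}
\chi G\longrightarrow T_\infty\in\mc K\quad\text{weakly}.
\end{equation}

\section{Gradient and torsion estimates}
\label{sec-estimates}

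We apply the two identities of Section~\ref{sec-prelim} to the approximate
solutions. The first gives gradient bounds that are uniform in $N$. These bounds
pay for the cut-offs in the second, which then forces the torsion to tend to
zero.

\subsection{A weighted gradient estimate}

In an $\omega$-unitary frame in which $G$ is diagonal with eigenvalues $G_i$, put
\[
H_{ki\bar j}=\frac{D_kG_{i\bar j}}{\sqrt{G_iG_j}},\qquad
\mc E=|H|^2+|\partial F|^2,\qquad
\eta=\delta(G)+\frac{n-1}2\,\partial\lambda .
\]
Since $D$ preserves $dV$, we have $\partial_k\log\det G=\sum_iH_{ki\bar i}$. Thus
$N|\partial\lambda|\leq C\sqrt{\mc E}$. The Cauchy--Schwarz inequality gives
$|\delta(G)|_G^2\leq(\tr G)|H|^2$. Using $\tr G^{-1}\leq N$, we obtain
\begin{equation}\label{eq-pointwise}
\begin{gathered}
y|\partial\lambda|\leq Cm\sqrt{\mc E},\qquad
|\partial u|\leq|H|+\frac CN\sqrt{\mc E}+C,\\
\frac{|\eta|_G^2}s\leq|H|^2+\frac{C}{\sqrt{Ns}}\,\mc E .
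\end{gathered}
\end{equation}
Almost everywhere on $\{\lambda=0\}$, we have simply $|\eta|_G^2\leq s|H|^2$.

\begin{lemma}\label{lem-weighted}
Let $K$ be large in terms of $N$ and $L$. Let $w>0$ be a Lipschitz function on
the bundle of real $(1,1)$-forms such that $w=f(u_1)$ where $|T|\geq L$ and
$ws\leq C$ where $|T|\leq3L$. Then
\[
\int_{\{|T|\leq2L\}}Q_w\leq C,
\]
where, for a constant $C_1$ depending only on $\omega$,
\[
Q_w=wm|H|^2-\partial(wm)\cdot\partial F
+m\,(2\eta-\partial s,\partial w)_G-C_1wy|\partial\lambda| .
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq-weitzenbock} to
\[
Z=wY=Z_1-f(u_1)\kappa T,\qquad Z_1=w\chi Y^+ .
\]
We have $2\delta(T)-\partial\tr T=2\eta-\partial s$. The form $Y$ is closed and
equals $Y^+$ where $\partial w\neq0$. Since
$|T|\,|Z|\leq C(\chi y+\kappa|T|^2)$, estimate \eqref{eq-mass} gives
\begin{equation}\label{eq-tested}
f(u_1)\int\langle DT,D(\kappa T)\rangle-\int\langle DT,DZ_1\rangle
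+\int m\,(2\eta-\partial s,\partial w)_G\leq C .
\end{equation}

Consider the first integral. The connections $D$ and $\nabla$ differ by a smooth
tensor. The terms containing the derivative of $\kappa$ are
$\frac12\partial\kappa\cdot\partial|T|^2\geq0$ and a contraction of $d\kappa$
with a smooth quadratic expression in $T$. Integrating the latter by parts, we
find
\begin{equation}\label{eq-penalty}
\int\langle DT,D(\kappa T)\rangle\geq c\int\kappa|\nabla T|^2-C\int\kappa|T|^2 .
\end{equation}

In the second integral write $T=G-\lambda\omega$. Integration by parts in the
term containing $\lambda D\omega$ gives
\[
\int\langle D(\lambda\omega),DZ_1\rangle
\geq\int\partial\lambda\cdot\partial\tr Z_1
-C_1\int(\lambda+|\partial\lambda|)\,w\chi y .
\]
Here $\int\lambda w\chi y\leq C$, because $\lambda\leq s$. Almost everywhere on
$\{|T|\leq2L\}$,
\begin{align*}
-\langle DG,DZ_1\rangle&=wm|H|^2-\partial(wm)\cdot\partial\log\det G,\\
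\partial\lambda\cdot\partial\tr Z_1&=\partial(wm)\cdot N\partial\lambda .
\end{align*}
These terms assemble to $Q_w$.

The remaining integrands involving $Z_1$ are supported in
$\{2L\leq|T|\leq3L\}$ and bounded there by $C(N,L)(1+|\nabla T|^2)$. On that set
$\kappa=K$. For large $K$, the gradient term is absorbed by $f(u_1)$ times the
first term on the right of \eqref{eq-penalty}. The constant term is then at most
$\kappa|T|^2$, whose integral is bounded by \eqref{eq-mass}.
\end{proof}

We fix $K=K(N)$ so that all the preceding statements hold.

\begin{prop}\label{prop-gradient}
We have $Q_f\geq-Cm$ almost everywhere on $\{|T|\leq2L\}$. Moreover,
\begin{equation}\label{eq-gradient}
\int_{\{|T|\leq2L\}}\frac{fm\,\mc E}{v^2}\leq C,\qquad
\int_{\{u_0<u<u_1\}}\frac{m\,|\partial u|_G^2}{u^2}\leq C .
\end{equation}
\end{prop}

\begin{proof}
Put $\sigma=-(\log f)'$ and $b=(\log(fh))'$, the derivatives being taken in $u$.
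By \eqref{eq-relation} and \eqref{eq-pointwise},
\[
\frac{Q_f}{fm}\geq\mc E-b\,\partial u\cdot\partial F
+\frac\sigma s\bigl(|\partial s-\eta|_G^2-|\eta|_G^2\bigr)-C\sqrt{\mc E}.
\]
The pair $(\sigma,b)$ is
\[
(0,2a)\ \text{ for }u<u_0,\qquad
(1-u^{-2},0)\ \text{ for }u_0<u<u_1,\qquad
(0,0)\ \text{ for }u>u_1 .
\]
On the two level sets $u=u_0,u_1$ we have $\partial u=0$ almost everywhere, and
we take $\sigma=b=0$.

In the first range, \eqref{eq-pointwise} bounds the right-hand side below by
$(1/u_0-C/N)\mc E-C\sqrt{\mc E}$. In the second range, it gives the lower bound
\[
\bigl(u^{-2}-CN^{-1/2}e^{-u/2}\bigr)\mc E
+\frac\sigma s|\partial s-\eta|_G^2-C\sqrt{\mc E}.
\]
Since $fv^2$ is bounded, it follows in every range that
\[
Q_f\geq fm\Bigl(\frac{\mc E}{4v^2}+\frac\sigma s|\partial s-\eta|_G^2\Bigr)-Cm .
\]
Lemma~\ref{lem-weighted} and \eqref{eq-mass} bound the integral of the first term
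on the right. This proves the first inequality in \eqref{eq-gradient}. For the
second, note that $\sigma\geq3/4$ and $f\geq e^{-1}/s$ in the middle range, while
\[
|\partial u|_G^2\leq\frac2{s^2}\bigl(|\partial s-\eta|_G^2+|\eta|_G^2\bigr)
\leq\frac Cs\Bigl(\frac{|\partial s-\eta|_G^2}s+\mc E\Bigr).\qedhere
\]
\end{proof}

\subsection{Vanishing of the torsion}

For a fixed $p>0$, consider the sets
\[
X_p=\{u\leq p,\ F\geq-p\},
\]
which depend on $N$. On $X_p$, the form $G$ is bounded and $\det G\geq e^{-p}$.
For large $N$ it follows that $\lambda=0$, $|T|\leq L$ and $Y=mT^{-1}$ there. The
quantities $T$, $T^{-1}$, $m$ and $1/m$ are bounded on $X_p$ independently of
$N$. Proposition~\ref{prop-gradient} thus gives
\begin{equation}\label{eq-local}
\int_{X_p}|\nabla T|^2\leq C(p).
\end{equation}

\begin{prop}\label{prop-torsion}
For every $p$, we have $\int_{X_p}(|\partial T|^2+|\partial\ell|^2)\to0$ as
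$N\to\infty$.
\end{prop}

\begin{proof}
Take $q>\max\{p,u_0\}$ and $r>p$. Let $\xi_1$ be the function of $u$ that equals
$1$ for $u\leq q$, equals $0$ for $u\geq q^2$, and is $2-\log u/\log q$ in
between. By \eqref{eq-gradient},
\begin{equation}\label{eq-capacity}
\int m\,|\partial\xi_1|_G^2\leq\frac C{(\log q)^2}.
\end{equation}
Let $\xi_2$ be the function of $F$ that equals $1$ for $F\geq-r$, equals $0$ for
$F\leq-2r$, and is affine in between. Put
\[
\xi=\xi_1\xi_2,\qquad \varpi=\min\{1,e^{\ell/(n+1)}\}.
\]
For large $N$, Lemma~\ref{lem-torsion} applies to $\phi=\varpi\xi^2$. The
derivative of $\varpi$ contributes at most
\[
\frac1{n+1}\int m\phi\,|\partial\ell|_T^2
\leq\frac{n-1}{2(n+1)}\int m\phi\,|\tau|_T^2,
\]
and can be absorbed. The Cauchy--Schwarz inequality then gives
\[
\int m\varpi\xi^2|\tau|_T^2\leq C\int m\varpi\,|\partial\xi|_T^2 .
\]

By the definition of $B$, we have $\ell\leq(n+1)F+(n-1)R-\log\rho$. On the
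support of $\xi$ we also have $\tr T^{-1}\leq ns^{n-1}e^{-F}$. Hence
$\varpi\tr T^{-1}\leq C(q)$ there, with a constant independent of $r$. The first
inequality in \eqref{eq-gradient} shows that the derivative of $\xi_2$
contributes at most $C(q)/r^2$. Consequently,
\[
\limsup_{N\to\infty}\int_{X_p}m\varpi\,|\tau|_T^2
\leq\frac C{(\log q)^2}+\frac{C(q)}{r^2}.
\]
Let $r\to\infty$ and then $q\to\infty$. The assertion about $\partial\ell$
follows from the inequality in Lemma~\ref{lem-torsion}.
\end{proof}

\begin{prop}\label{prop-constant}
Along a subsequence, $\ell$ converges in measure to a constant $\ell_\infty$ with
$|\ell_\infty|\leq C$.
\end{prop}

\begin{proof}
By \eqref{eq-elementary},
\begin{equation}\label{eq-ell}
\log\rho-2\log m\leq\ell\leq2F-\log\rho\leq2s-\log\rho .
\end{equation}
In view of \eqref{eq-mass}, the distributions of $\ell$ under $dV$ form a tight
family, and $|\ell|\leq C$ on a set of volume at least $1/2$. Pass to a
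subsequence along which these distributions converge.

Let $\psi$ be a compactly supported Lipschitz function on $\mb R$, and let
$\xi_1$ be as in the preceding proof. By \eqref{eq-ell}, the function
$\psi(\ell)\xi_1$ vanishes outside some $X_p$. Where it does not vanish, $m$ has
a positive lower bound independent of $q$. We also have
$|\partial\xi_1|\leq\sqrt s\,|\partial\xi_1|_G$.
Proposition~\ref{prop-torsion}, \eqref{eq-capacity} and \eqref{eq-mass} now give
\[
\limsup_{N\to\infty}\int\bigl|\partial(\psi(\ell)\xi_1)\bigr|
\leq\frac{C(\psi)}{\log q}.
\]
Furthermore, $\vol\{\xi_1\neq1\}\leq Ce^{-q}+o(1)$. Apply the $L^1$ Poincar\'e
inequality and let $q\to\infty$. We find that $\psi(\ell)$ minus its mean tends
to zero in $L^1$. This holds for every $\psi$, so the limiting distribution is a
point mass.
\end{proof}

The bound on $\ell_\infty$ does not depend on $R$. By \eqref{eq-ell}, we can
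therefore fix $R$, depending only on $X$, $\omega$, $T_0$ and $\rho$, so that
$F>-R$ wherever $|\ell-\ell_\infty|\leq1$. On that set $B(F)=F$, and hence
\begin{equation}\label{eq-equation}
e^F=\sqrt{\rho h}\;e^{\ell/2},\qquad m=\sqrt{\rho h}\;e^{-\ell/2}.
\end{equation}

\section{Construction of a closed current and proof of the main theorem}
\label{sec-proof}

We verify the two hypotheses of Theorem~\ref{thm-BGL}. The choice $a=0$ in
\eqref{eq-data} bounds the volumes in $\mc K$, and the choice $a=1-1/u_0$
produces a closed current. We then deduce the results of the introduction.

\subsection{A bound for the volumes}

The last step of the following proof, which compares nearby densities, is taken
from \cite{CZ26a,CZ26b}.

\begin{prop}\label{prop-volume}
There is a constant $V$ such that $\int\det T'_\ac\leq V$ for every
$T'\in\mc K$.
\end{prop}

\begin{proof}
For a smooth function $\mu>0$ with $\int\mu=1$, let $V(\mu)$ be the supremum of
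the numbers $z$ such that some $S\in\mc K$ satisfies $\det S_\ac\geq z\mu$ almost
everywhere. It is positive because $T_0\geq\omega$, and finite because all
currents in $\mc K$ have the same mass. We claim that
\begin{equation}\label{eq-claim}
\int(\det T'_\ac)^{1/n}\mu^{1-1/n}\leq V(\mu)^{1/n}
\qquad(T'\in\mc K).
\end{equation}

Carry out the construction with $\rho=\mu^2$, $a=0$, the given $T'$ and a large
$u_0$. Then $h=1$ for $u\leq u_0$, and $1\leq h\leq1+e^{-u_0}s$ everywhere. Put
$z=e^{\ell_\infty/2}$. By Proposition~\ref{prop-constant}, there are sets
$\Omega_N$ with $\vol\Omega_N\to1$ on which $|T|\leq L$ and $\ell\to\ell_\infty$
uniformly. On $\Omega_N$, equation \eqref{eq-equation} gives
$\det G\geq e^F\geq(z-o(1))\mu$. Lemma~\ref{lem-det} and \eqref{eq-limit} show
that $z\leq V(\mu)$.

By \eqref{eq-m-bound} and \eqref{eq-elementary}, we have
$m\leq\varepsilon y+C_\varepsilon e^{u_0}$. Hence the integral of $\chi m$ over
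$X\setminus\Omega_N$ tends to zero. Using \eqref{eq-equation} and
\eqref{eq-mass}, we obtain
\[
\limsup_{N\to\infty}\int\chi m\leq z^{-1}(1+Ce^{-u_0}).
\]
On $\Omega_N'=\Omega_N\cap\{u\leq u_0\}$ we have $\lambda=0$ and
$\det Y^+=\mu^{n-1}e^{-(n+1)\ell/2}$. Insert the arithmetic--geometric mean
inequality into \eqref{eq-comparison}. It gives
\[
\limsup_{N\to\infty}\int_{\Omega_N'}(\det U_t^\circ)^{1/n}\mu^{1-1/n}
\leq z^{1/n}(1+Ce^{-u_0})\leq V(\mu)^{1/n}(1+Ce^{-u_0}).
\]
The integrands converge in $L^1(X)$ to that of \eqref{eq-claim}, and
$\vol(X\setminus\Omega_N')\leq Ce^{-u_0}+o(1)$. Letting $u_0\to\infty$ proves the
claim.

For two densities $\mu$ and $\nu$, the claim implies
\[
V(\mu)^{1/n}\geq V(\nu)^{1/n}\int\nu^{1/n}\mu^{1-1/n}.
\]
Divide the segment from $\nu$ to $\mu$ into $j$ equal parts. For consecutive
densities the last integral is $1-O(j^{-2})$, since its first-order term
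vanishes. Multiplying the $j$ inequalities and letting $j\to\infty$ gives
$V(\mu)\geq V(\nu)$. Thus $V(\mu)$ is a constant $V$. Taking the supremum over
$\mu$ in \eqref{eq-claim} and using the converse of H\"older's inequality proves
the proposition.
\end{proof}

Let $e_2$ denote the second elementary symmetric function of the eigenvalues.

\begin{cor}\label{cor-volume}
If $\varphi$ is smooth and $\omega+dd^c\varphi>0$, then
$\int\det(\omega+dd^c\varphi)\leq V$. If $S\in\mc K$, then
$\int e_2(S_\ac)\leq2^nV$.
\end{cor}

\begin{proof}
The current $T_0+dd^c\varphi$ belongs to $\mc K$ and dominates
$\omega+dd^c\varphi$. For the second assertion, use $(S+T_0)/2\in\mc K$ and
$e_2(S_\ac)\leq\det(S_\ac+\omega)$.
\end{proof}

\subsection{The closed current}
\label{subsec-closed}

Since $\ell$ is asymptotically constant, we can use Lemma~\ref{lem-weighted} a
second time with a better weight. This controls the error made in cutting off
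the large values of $T$.

\begin{prop}\label{prop-closed}
There is a closed positive $(1,1)$-current $A$ on $X$ such that
$\det A_\ac\geq c>0$ almost everywhere.
\end{prop}

\begin{proof}
Carry out the construction with $\rho=1$, $a=1-1/u_0$ and $T'=T_0$. Let
$\psi=\psi(\ell)$ be a Lipschitz function with values in $[0,1]$, equal to $1$
near $\ell_\infty$ and to $0$ for $|\ell-\ell_\infty|\geq1$. By \eqref{eq-ell},
the set $\{\psi\neq0,\ u\leq u_0+1\}$ lies in $X_p$ for some $p$ independent of
$N$. The same is true if $\psi\neq0$ is replaced by $|\ell-\ell_\infty|\leq1$.

\smallskip
\noindent\emph{Step 1: the improved gradient estimate.}
We show that
\begin{equation}\label{eq-improved}
\limsup_{N\to\infty}\int_{\{u<u_0\}}\psi\,s\,|\partial u|_G^2\leq Cu_0 .
\end{equation}
Put $f_*=f(u_0)e^{a(u_0-u)}$. Let $w=(1-\psi)f+\psi f_*$ for $u\leq u_0$, and
$w=f$ otherwise. Since $f_*s\leq1$ for $u\leq u_0$, Lemma~\ref{lem-weighted}
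applies to $w$. On $\{u<u_0\}$,
\[
Q_w=(1-\psi)Q_f+\psi Q_{f_*}+\mc O .
\]
Here $\mc O$ denotes a term supported in $X_p$ and bounded by
$C(p)|\partial\ell|(1+|\nabla T|)$. Such a term tends to zero in $L^1$ by
\eqref{eq-local} and Proposition~\ref{prop-torsion}.

Where $\psi\neq0$ and $u<u_0$, we have $\lambda=0$ and $h=e^{2au}$. Equation
\eqref{eq-equation} gives
\[
f_*m=e^{-1-1/u_0-\ell/2}\geq c .
\]
In particular, $\partial(f_*m)$ is a bounded multiple of $\partial\ell$. Using
$|\eta|_G^2\leq s|H|^2$ and $a\geq1-a=1/u_0$, we find
\[
\psi Q_{f_*}
=\psi f_*m\Bigl(|H|^2+\frac as\bigl(|\partial s-\eta|_G^2-|\eta|_G^2\bigr)\Bigr)
+\mc O
\geq\frac c{u_0}\,\psi\,\frac{|\partial s|_G^2}s+\mc O .
\]
As $Q_f\geq-Cm$, Lemma~\ref{lem-weighted} and \eqref{eq-mass} yield
\eqref{eq-improved}.

\smallskip
\noindent\emph{Step 2: the mixed mass.}
Let $\xi$ be a Lipschitz function of $u$ with values in $[0,1]$, equal to $1$ for
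$u\leq u_0$ and to $0$ for $u\geq u_0+1$. By \eqref{eq-local}, the forms
$\xi\psi T$ are bounded in $W^{1,2}\cap L^\infty$. A subsequence therefore
converges in $L^2$. Since $0\leq\xi\psi T\leq\chi G$, the limit is at most
$(T_\infty)_\ac$. Corollary~\ref{cor-volume} gives
\begin{equation}\label{eq-e2}
\limsup_{N\to\infty}\int_{\{u<u_0\}}\psi^2e_2(T)\leq2^nV .
\end{equation}

\smallskip
\noindent\emph{Step 3: the cut-off.}
Define
\[
A_N=\max\{1-u/u_0,0\}\,\psi^2\,T .
\]
These forms are semipositive and have mass at most $C$. By
Proposition~\ref{prop-torsion}, the terms of $\partial A_N$ containing
$\partial T$ or $\partial\psi$ tend to zero in $L^1$. In a frame diagonalizing
$T=G$, the components of $\partial u\wedge T$ have modulus $|\partial_iu|\,G_j$
with $i\neq j$. Hence
\[
|\partial u\wedge T|\leq C\sqrt s\,|\partial u|_G\,\sqrt{e_2(T)} .
\]
By \eqref{eq-improved}, \eqref{eq-e2} and the Cauchy--Schwarz inequality,
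\[
\limsup_{N\to\infty}\int|\partial A_N|
\leq\frac C{u_0}\sqrt{u_0}=\frac C{\sqrt{u_0}} .
\]
On the set where $\psi=1$ and $u\leq u_0/2$, equation \eqref{eq-equation} gives
$\det A_N\geq c$. The complement of this set has volume at most
$Ce^{-u_0/2}+o(1)$.

The constants $c$ and $C$ are independent of $u_0$. Let $u_0\to\infty$, choose
for each $u_0$ a sufficiently large $N$, and take a weak limit $A$ of the
corresponding forms $A_N$. It is real and positive, and $\partial A=0$, so it is
closed. Lemma~\ref{lem-det} gives $\det A_\ac\geq c$.
\end{proof}

\subsection{Proofs of the main results}

It remains to combine the preceding propositions with some duality arguments. We
use the fact that every positive definite $(n-1,n-1)$-form is the $(n-1)$-st
power of a Hermitian metric \cite{Mi82}.

\begin{proof}[Proof of Theorem~\ref{main-thm}]
(i)$\Rightarrow$(ii). A manifold in class $\mc C$ is balanced \cite{AB95} and
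carries a K\"ahler current \cite[Theorem 3.4]{DP04}.

(ii)$\Rightarrow$(i). Corollary~\ref{cor-volume} and
Proposition~\ref{prop-closed} supply the two hypotheses of
Theorem~\ref{thm-BGL}.

(ii)$\Rightarrow$(iv). Let $T_0\geq\omega$ be pluriclosed, with smooth
representative $\vartheta$. Suppose that the metrics $\gamma_j$ are balanced and
that $\gamma_j^{n-1}$ converges to a $\partial\bar\partial$-exact current. Then
\[
\int_X\omega\wedge\gamma_j^{n-1}\leq\int_XT_0\wedge\gamma_j^{n-1}
=\int_X\vartheta\wedge\gamma_j^{n-1}\longrightarrow0,
\]
so the limit is zero.

(iv)$\Rightarrow$(iii). Suppose that the masses of a sequence of positive forms
in a fixed balanced class tend to infinity, and rescale the forms to have mass
one. A subsequence converges to a positive current of mass one whose Bott--Chern
class is zero. This contradicts (iv).

(iii)$\Rightarrow$(ii). Let $M$ bound the masses. In the space of smooth real
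$(n-1,n-1)$-forms, the open convex set
\[
\mc U=\Bigl\{Z>0:\int_X\omega\wedge Z>M\Bigr\}
\]
does not meet the affine space $\omega^{n-1}+\operatorname{im}dd^c$. By the
Hahn--Banach theorem, there is a real $(1,1)$-current $T$ that vanishes on
$\operatorname{im}dd^c$ and satisfies $T(Z)>T(\omega^{n-1})$ on $\mc U$. Thus $T$
is pluriclosed and nonzero. Since $\mc U$ is stable under adding semipositive
forms, $T$ is positive, and so $T(\omega^{n-1})>0$. Rescaling $Z$ now gives
$T\geq M^{-1}T(\omega^{n-1})\,\omega$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-lamari}]
(i) Let $T$ be the given current. By Theorem~\ref{main-thm}, there is a
modification $\pi:\tilde X\to X$ with $\tilde X$ K\"ahler. The
$\partial\bar\partial$-lemma holds on $X$ \cite[Theorem 5.22]{DGMS75}, so the
Aeppli class of $T$ contains a smooth closed form $\vartheta$. Let $\vartheta'$
be a smooth closed form in the class of a K\"ahler current, and choose
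$\varepsilon>0$ with $T-\varepsilon\vartheta'\geq0$.

The duality theorem of \cite{To26} states that a real $(1,1)$-class on a compact
K\"ahler manifold is pseudoeffective if it is nonnegative on all classes
$\nu_*(\omega_1\wedge\dots\wedge\omega_{n-1})$, where $\nu$ is a modification and
the $\omega_i$ are K\"ahler forms on its source. For such data over $\tilde X$,
the current
\[
Y=\pi_*\nu_*(\omega_1\wedge\dots\wedge\omega_{n-1})
\]
is closed and positive. It has $L^1$ coefficients, since $\pi\circ\nu$ is an
isomorphism outside sets of measure zero. Corollary~\ref{cor-pairing} gives
$\int_X(\vartheta-\varepsilon\vartheta')\wedge Y\geq0$. Hence
$\pi^*[\vartheta-\varepsilon\vartheta']$ is pseudoeffective, and so is its direct
image $[\vartheta-\varepsilon\vartheta']$. Adding $\varepsilon$ times a K\"ahler
current in $[\vartheta']$ proves the assertion.

(ii) Necessity is immediate. Conversely, $\alpha-\omega$ defines a linear
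functional on the smooth closed real $(n-1,n-1)$-forms which is nonnegative on
the semipositive ones. This subspace contains a positive definite form. By the
Hahn--Banach theorem, the functional extends to a positive current $S$. The
current $T=\omega+S$ agrees with $\alpha$ on all closed forms. It is therefore
pluriclosed and lies in the Aeppli class of $\alpha$. By (i), this Aeppli class
contains a K\"ahler current. By the $\partial\bar\partial$-lemma, the Bott--Chern
class of that current is $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-image}]
Let $\omega$ be a Hermitian metric on $X$ with $\pi^*\omega\leq\omega_W$. The
current $T=\pi_*(\omega_W^{r+1})$ is pluriclosed and satisfies
\[
T\geq\pi_*(\omega_W^r\wedge\pi^*\omega)=\pi_*(\omega_W^r)\,\omega .
\]
At a regular value of $\pi$, the function $\pi_*(\omega_W^r)$ is the integral of
$\omega_W^r$ over the fiber. Lelong's lower bound for the volumes of analytic
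sets bounds it below by a positive constant. Thus $T$ is strictly positive, and
Theorem~\ref{main-thm} applies.
\end{proof}

\end{document}
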